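\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem*{defi*}{Definition}
\numberwithin{equation}{section}

\newcommand{\CO}{\mathcal O}
\newcommand{\CW}{\mathcal W}
\newcommand{\FM}{\mathfrak m}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\rank}{rank}

\begin{document}

\title{Counting automorphic orbits in free groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an analogue of Mirzakhani's curve counting theorem for $\Out(F_n)$, finding the asymptotic growth of every orbit of conjugacy classes in a free group of rank at least three.
\end{abstract}
\maketitle

\section{Introduction}

Fix a free group $F$ with basis $X=\{x_1,\dots,x_n\}$, where $n\ge 3$. We think of a non-trivial conjugacy class in $F$ as a cyclically reduced cyclic word $v$, write $|v|$ for its length, and say that two classes are \emph{of the same type} if they lie in the same orbit of $\Out(F)$. This paper is about the function
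$$N_w(L)=|\{v\text{ of type }w\text{ with }|v|\le L\}|.$$

For curves on an orientable hyperbolic surface, with the mapping class group in the role of $\Out(F)$, Mirzakhani \cite{M1,M2} proved that the corresponding function is asymptotic to a constant times a power of $L$. Erlandsson and Souto \cite{ES} extended this to orientable hyperbolic orbifolds, for a class of length functions which includes word length. Such results cover the free group of rank two, whose outer automorphisms all come from the punctured torus and whose infinite orbits grow quadratically \cite{E}.

In higher rank most automorphisms come from no surface. To our knowledge, the growth of $N_w$ was then known only for primitive elements and their powers. Following the bounds in \cite{BMS,BV,Sh}, Puder and Wu \cite{PW} proved that among primitive cyclic words of length $L$, the proportion of those in which some letter occurs exactly once tends to $1$. Hence $N_{x_1}(L)$ is asymptotic to a multiple of $(2n-3)^L$. They asked how the other orbits grow.

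The answer involves the \emph{splittings} of $F$. By this we mean the decompositions $F=P*Q$ with $P$ and $Q$ non-trivial, which we call \emph{separating}, and the HNN decompositions $F=P*_{\{1\}}$, which we call \emph{non-separating}. Given a splitting $S$, let $r(S)$ be the largest rank of a vertex group and let $\iota(w,S)$ be the translation length of $w$ in the Bass--Serre tree. Set
\begin{equation}\label{eq lambda}
\lambda=\max_{S:\ \iota(w,S)>0}\big(2r(S)-1\big)^{1/\iota(w,S)}
\end{equation}
and call $S$ \emph{optimal} if it realizes the maximum. We will see that all optimal splittings have the same $r=r(S)$ and the same $m=\iota(w,S)$.

\begin{theorem}\label{main}
Let $F$ be free of rank $n\ge 3$ and let $w$ be a non-trivial conjugacy class. There is $b\in\{0,1,2\}$ such that the limit
$$\lim_{L\to\infty}\frac{N_w(L)}{L^b\cdot\lambda^L}$$
exists and is positive along each residue class of $L$ modulo $m$. If $w$ is a power of a primitive element then $b=0$. Otherwise:
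\begin{itemize}
\item $b=2$ if there is a decomposition $F=P*\langle t\rangle$ such that both it and the non-separating splitting with vertex group $P$ are optimal;
\item $b=1$ if this is not the case, but either $2r=n$ or some non-separating splitting is optimal;
\item $b=0$ in all remaining cases.
\end{itemize}
\end{theorem}

Some remarks on the statement:
\medskip

\noindent{\bf (1)} In a normal form for $w$, the number $\iota(w,S)$ counts the syllables if $S$ is separating and the stable letters if it is not. In particular $\lambda\le\sqrt{2n-3}$ unless $w$ is primitive.

\noindent{\bf (2)} All three values of $b$ occur. The words
$$x_1^k\cdots x_n^k\ \ (k\ge 3),\qquad [x_1,x_2],\qquad x_1^2\cdots x_n^2$$
have $\lambda=\sqrt{2n-3}$, and they have $b=0$, $1$ and $2$ respectively. Since all commutators have even length, the residue classes cannot be avoided.

\noindent{\bf (3)} Puder and Wu suggested that the growth rate should be $(2n-3)^{1/\mu}$, where $\mu$ is the least positive number of times a letter occurs in a word of type $w$. This is what \eqref{eq lambda} gives if one only allows non-separating splittings, and it is too small in general. Indeed, no Whitehead move shortens $x_1^k\cdots x_n^k$, and up to permuting the letters a Whitehead move changes the number of occurrences of only one of them. Whitehead's theorem \cite[Section I.4]{LS} thus gives $\mu=k$ for this word, while its growth rate does not depend on $k\ge 2$.

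\noindent{\bf (4)} Unlike \cite{ES}, we only treat one notion of length, namely word length with respect to a basis. We also do not compute the value of the limit.
\medskip

Behind the counting theorems for surfaces and orbifolds is the convergence of certain measures on the space of currents to the Thurston measure \cite{ES,Book}. There is a limiting measure in our setting as well. Recall \cite{K} that a current on $F$ can be seen as a finite measure on the space of bi-infinite reduced words, invariant under the shift and under inversion. A cyclic word $v$ defines a current of mass $|v|$. For $A\subset X$ let $\mu_A$ be the current of mass $1$ under which all reduced words of a given length in the letters of $A$ are equally likely.

\begin{theorem}\label{currents}
With the same notation, the limit
$$\FM=\lim_{L\to\infty}\frac 1{N_w(L)}\sum_{v\text{ of type }w,\ |v|\le L}\delta_{\frac 1Lv}$$
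exists in the weak-*-topology. Let $A$ be uniformly distributed among the subsets of $X$ with $r$ elements. If $2r>n$ then $\FM$ is the law of $\mu_A$. If $2r=n$ then $\FM$ is the law of $t\mu_A+(1-t)\mu_{X\setminus A}$, where $t$ is uniform in $[0,1]$ and independent of $A$.
\end{theorem}

The polynomial growth familiar from surfaces is still present, but in a small part of the orbit. The \emph{Whitehead graph} of a cyclic word has vertex set $X^{\pm1}$ and an edge from $x^{-1}$ to $x'$ for every pair $xx'$ of consecutive letters. Say that the word is \emph{taut} if this graph is connected and has no cut vertex.

\begin{theorem}\label{taut words}
For every $w$ there is $C$ such that at most $C\cdot L^{18|w|+1}$ words of type $w$ and length at most $L$ are taut.
\end{theorem}

Here is how the proof of Theorem \ref{main} goes. Suppose that $x_n^{\pm1}$ occurs $m$ times in $w$. Substituting $u_1x_nu_2$ for $x_n$, where $u_1$ and $u_2$ are arbitrary words in the other letters, produces many words of type $w$, and their number grows at the rate $(2n-3)^{1/m}$. Every splitting gives rise to such substitutions. The point is to show that nothing else matters.

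The first difficulty is that an automorphism taking $w$ to $v$ can be far longer than $v$. We get around it by unfolding $v$ to a loop in a graph where it is taut, and by proving a version of Theorem \ref{taut words} for graphs. This leaves polynomially many loops, and we have to count the ways to label them. To do so we fold the graph back to the rose. Once two edges have been folded together, the loop crosses them so often that we can afford to guess their label. Because of this the folding takes a bounded number of steps, and all but at most three of the steps carry less information per letter than $\log\lambda$. The outcome is Proposition \ref{main proposition}, which describes the orbit in terms of words with at most three variables.

Several of our tools are borrowed. Folds are due to Stallings \cite{St}. Lemma \ref{lem pinch} is a form of a result of Silva--Weil \cite{SW} and Puder \cite{P}. Lemmas \ref{lem unfold} and \ref{lem rigid} are versions of Whitehead's cut vertex lemma \cite{Wh}, argued as in \cite{HW,Wi}. Encoding cancellation by pairings of intervals goes back to Makanin \cite{Mak}, and Lemma \ref{lem restriction} uses the transmission and truncation moves of Agol, Hass and Thurston \cite{AHT}. We prove what we need. The one substantial result which we quote is that of \cite{PW}, and only for powers of primitive elements.

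\subsection*{Plan of the paper}
Section \ref{sec graphs} fixes terminology on splittings and graphs. Section \ref{sec templates} introduces templates and states Proposition \ref{main proposition}. Taking the proposition for granted, we deduce Theorems \ref{main} and \ref{currents} in Section \ref{sec main}. Theorem \ref{taut words} is proved in Section \ref{sec taut}, and the proposition in Section \ref{sec proof}.

\section{Splittings and graphs}\label{sec graphs}

From now on $w$ is fixed and $\CO$ is its orbit under $\Out(F)$. All constants may depend on $n$ and $w$.

\subsection{Optimal splittings}
Every splitting satisfies $\lceil n/2\rceil\le r(S)\le n-1$. Since $r(S)$ takes finitely many values and $\iota(w,S)$ is an integer, the maximum in \eqref{eq lambda} is attained, and $\lambda>1$.

\begin{lemma}\label{lem unique}
All optimal splittings have the same $r=r(S)\ge 2$ and the same $m=\iota(w,S)$. We have $\lambda^m=2r-1$, and $m=1$ only if $w$ is primitive.
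\end{lemma}
\begin{proof}
If $(2r-1)^{1/m}=(2r'-1)^{1/m'}$ then $2r-1$ and $2r'-1$ are powers of a common integer, which is at least $3$. Both lie between $n-1$ and $2n-3$, so they are equal. If $\iota(w,S)=1$ then $S$ is non-separating and $w$ contains the stable letter exactly once.
\end{proof}

If $w$ is the $k$-th power of a primitive element then $(r,m)=(n-1,k)$ and $N_w(L)=N_{x_1}(\lfloor L/k\rfloor)$. In that case Theorems \ref{main} and \ref{currents} follow from the result of Puder and Wu stated in the introduction. We thus make the following convention:
\begin{quote}
Except in Section \ref{sec taut}, we assume that $w$ is not a power of a primitive element. In particular $m\ge 2$.
\end{quote}

\subsection{Folds and pinches}
Graphs are finite, and connected unless they are given as subgraphs. The rank of a graph is that of its fundamental group, and its \emph{core} is what remains after removing all hanging trees. Morphisms send edges to edges. A \emph{labeling} is a morphism to the rose $R$ whose petals are the elements of $X$. For $A\subset X$ we write $R_A$ for the corresponding subrose, and we say that a word is \emph{spelled in $A$} if its letters belong to $A^{\pm1}$.

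A morphism $g:G'\to G$ is \emph{good} if it maps $\pi_1(G')$ isomorphically onto a free factor of $\pi_1(G)$. Compositions of good morphisms are good. A \emph{fold} identifies two oriented edges of $G'$ having the same initial vertex and the same image. If $g$ is good then these edges have distinct terminal vertices, and the fold is a homotopy equivalence. A \emph{pinch} identifies two vertices having the same image.

\begin{lemma}\label{lem pinch}
A good immersion $g:G'\to G$ which is not injective factors as a pinch followed by a good morphism. Hence every good morphism is a composition of folds, pinches and an embedding, with all intermediate morphisms to $G$ good.
\end{lemma}
\begin{proof}
Attach subdivided circles to $G'$ and extend $g$ to a morphism $G^+\to G$ which is a homotopy equivalence. Fold $G^+$ until the map is an immersion, and hence an embedding. Consider the first fold after which $G'$ is no longer embedded. It identifies exactly one pair of vertices, and both of them lie in $G'$. It does not identify two edges of $G'$, because $g$ is an immersion. The pinched graph is thus a subgraph of a graph which maps to $G$ by a homotopy equivalence, so its morphism to $G$ is good. The last claim follows because folds and pinches decrease the number of vertices.
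\end{proof}

\subsection{Models}
A \emph{model} is a pair $(G,c)$ consisting of a graph and a cyclically reduced loop $c$ crossing every edge, such that some isomorphism from $\pi_1(G)$ onto a free factor of $F$ sends $c$ into $\CO$. Any two isomorphisms onto free factors differ by an automorphism of $F$. So every good labeling of $G$ sends $c$ into $\CO$.

A model has no vertex of valence one. The \emph{multiplicity} $m_e$ of an edge $e$ is the number of times $c$ crosses it, in either direction. If $G$ has rank $n$ then collapsing the complement of $e$ gives the splitting \emph{dual} to $e$. In saying that this splitting is optimal we identify $\pi_1(G)$ with $F$ so that $c$ becomes $w$.

\begin{lemma}\label{lem edge}
Let $(G,c)$ be a model and let $e,e'$ be edges of $G$.
\begin{enumerate}
\item We have $\lambda^{m_e+m_{e'}}>2n-1$.
\item If $H\subset G\setminus e$ is a connected subgraph of rank $\rho$ then $2\rho-1\le\lambda^{m_e}$. In case of equality we have $(\rho,m_e)=(r,m)$, the graph $G$ has rank $n$, the splitting dual to $e$ is optimal, and the component of $G\setminus e$ containing $H$ has rank $r$.
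\end{enumerate}
\end{lemma}
\begin{proof}
Attach $n-\rank(G)$ circles at a vertex of $H$. The splitting $S$ dual to $e$ in the new graph has $\iota(w,S)=m_e$, so that $2r(S)-1\le\lambda^{m_e}$. If $\rho'$ is the rank of the component of $G\setminus e$ containing $H$, then
$$\rho\le\rho'+n-\rank(G)\le r(S).$$
This and Lemma \ref{lem unique} give (2). Taking $H$ to be a vertex we also get $\lambda^{m_e}\ge 2\lceil n/2\rceil-1$ for every edge. Now (1) follows because $(2\lceil n/2\rceil-1)^2>2n-1$ for $n\ge 3$.
\end{proof}

\section{Templates}\label{sec templates}

Consider a cyclic word $W$ in the letters $X^{\pm1}$, which we call \emph{constants}, and in \emph{variables} $y_1^{\pm1},\dots,y_p^{\pm1}$, where $p\ge 0$. Suppose that each $y_j$ comes with an \emph{alphabet} $A_j\subset X$ of $r$ letters, and that $y_j^{\pm1}$ occurs exactly $m$ times. An \emph{instance} of $W$ is a tuple $u=(u_1,\dots,u_p)$ of non-empty reduced words, with $u_j$ spelled in $A_j$, such that the word $W(u)$ obtained by substitution is cyclically reduced. If $|W|$ denotes the number of constants, then
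$$|W(u)|=|W|+m\cdot(|u_1|+\dots+|u_p|).$$
Whether $u$ is an instance depends only on the first and last letters of the $u_j$. Note that every $y\in\{y_j,y_j^{-1}\}$ occurs $m$ times in $W$ and $W^{-1}$ taken together.

\begin{defi*}
We call $W$ a \emph{template} if the following hold.
\begin{itemize}
\item[(T1)] It has an instance, and $W(u)\in\CO$ for every instance $u$.
\item[(T2)] There are no $y,y'\in\{y_1^{\pm1},\dots,y_p^{\pm1}\}$ with the same alphabet, and no word $z$ spelled in that alphabet, such that all $m$ occurrences of $y$ in $W$ and $W^{-1}$ are followed by $zy'$. Here $z$ may be empty.
\end{itemize}
\end{defi*}

Condition (T2) says that no two variables can be merged into one. It cannot fail with $y'=y^{-1}$: inverting $yzy^{-1}$ would give $z=z^{-1}$, so $z$ would be empty and there would be no instance.

For the rest of the paper, $b$ is the number specified by the three cases in Theorem \ref{main}.

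\begin{lemma}\label{lem existence}
There is a template with $b+1$ variables. Their alphabets are equal if $2r>n$ and complementary if $2r=n$.
\end{lemma}
\begin{proof}
Set $A=\{x_1,\dots,x_r\}$. Replacing $w$ by another word of its type, we may assume that the splittings appearing in the definition of $b$ are the standard ones with vertex group $P=\langle A\rangle$. Any finitely many non-trivial elements of $P$ can be simultaneously conjugated so that they all begin with $x^{-1}$ and end with $x$, for one and the same letter $x\in A^{\pm1}$. For this it suffices to conjugate by a long initial segment of an infinite reduced word which is not eventually periodic. We call this \emph{normalizing}. It is realized by an automorphism of $F$ fixing the letters outside of $A$.

Suppose first that $b=0$ or $2r=n$. Then $w=\prod_{i=1}^{m/2}a_ib_i$ with non-trivial $a_i\in P$ and $b_i\in\langle X\setminus A\rangle$. Normalize the $a_i$, and also the $b_i$ if $2r=n$. In these two cases take respectively
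$$W=\prod_i y_1^{-1}a_iy_1\cdot b_i\quad\text{and}\quad W=\prod_i y_1^{-1}a_iy_1\cdot y_2^{-1}b_iy_2,$$
with $A_1=A$ and $A_2=X\setminus A$.

Suppose next that $b=2$. Then $w=\prod_{i=1}^{m/2}x_n^{k_i}a_i$ with $a_i\in P\setminus\{1\}$, $k_i\neq 0$ and $\sum|k_i|=m$. Normalize the $a_i$ and take
$$W=\prod_i(y_1x_ny_2)^{k_i}\cdot y_3^{-1}a_iy_3,$$
with all alphabets equal to $A$.

In the remaining case $w=\prod_{i=1}^mx_n^{\pm1}a_i$ with $a_i\in P$. Apply $x_n\mapsto sx_nt$, where $s$ and $t^{-1}$ are long initial segments of two infinite reduced words in $A$ which have no common tail and are not eventually periodic. Afterwards all $a_i$ are non-trivial, the letter preceding $x_n$ is always the same, and so is the letter following it. Let $W$ be obtained by substituting $y_1x_ny_2$ for $x_n$, with both alphabets equal to $A$.

In all cases $W$ has instances because $r\ge 2$, and $W(u)$ is visibly an automorphic image of $w$. To check (T2), go through the possible $y$. Each of them is followed by a letter outside of its alphabet, or by a variable with another alphabet, or by words of the form $zy^{-1}$, with two exceptions. In the second case, each of $y_3$, $y_2$ and $y_1^{-1}$ has two different successors, because some $|k_i|$ is at least $2$. In the third case, if $y_2$ were always followed by the same $zy_1$, or $y_1^{-1}$ by the same $z^{-1}y_2^{-1}$, then $w$ would be a power of the primitive element $x_nz$.
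\end{proof}

The following proposition says that templates account for the whole orbit, and that there are few of them.

\begin{prop}\label{main proposition}
There are a set $\CW$ of templates and a number $1<\lambda_0<\lambda$ with the following properties.
\begin{enumerate}
\item Every element of $\CO$ is of the form $W(u)$ for some $W\in\CW$ and some instance $u$.
\item Every $W\in\CW$ has at most $b+1$ variables. Their alphabets are equal if $2r>n$. If $2r=n$ and there are two variables, their alphabets are complementary.
\item The number of $W\in\CW$ with $|W|\le M$ is $O(\lambda_0^M)$.
\end{enumerate}
\end{prop}

The proof occupies Section \ref{sec proof}.

\section{Main results}\label{sec main}

Assuming Proposition \ref{main proposition}, we now prove Theorems \ref{main} and \ref{currents}. We add to $\CW$ the template from Lemma \ref{lem existence}, and let $\CW_M$ be the finite set of those $W\in\CW$ which have exactly $p=b+1$ variables and satisfy $|W|\le M$. We always take $M$ so large that $\CW_M\neq\emptyset$.

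\subsection{Counting instances}
The number of reduced words of length $l$ spelled in $r$ letters, with prescribed first and last letter, is $\frac 1{2r}(2r-1)^{l-1}+O(1)$. Recall also that $2r-1=\lambda^m$. Summing over the possible lengths we get two facts.
\begin{itemize}
\item[(I1)] A template $W$ with $q\ge 1$ variables has at most $C\cdot L^{q-1}\lambda^{L-|W|}$ instances with $|W(u)|\le L$, where $C$ does not depend on $W$.
\item[(I2)] Fix $W\in\CW_M$ and prescribe the first and last $E$ letters of every $u_j$, in a way compatible with $u$ being an instance. The number of such instances with $|W(u)|\le L$ is asymptotic to $\kappa\cdot L^b\lambda^L$, where $\kappa>0$ depends on $L$ only through its residue modulo $m$.
\end{itemize}
Let $N^M(L)$ be the number of words of length at most $L$ which come from a template in $\CW_M$. Proposition \ref{main proposition} and (I1) give
\begin{equation}\label{eq tail}
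0\le N_w(L)-N^M(L)\le\big(C(\lambda_0/\lambda)^M+o(1)\big)\cdot L^b\lambda^L,
\end{equation}
where $o(1)$ refers to $L\to\infty$ and accounts for the templates with fewer variables.

\subsection{Words with several presentations}
It remains to deal with the fact that a word can come from several instances. Fix $M$ and an integer $D$, and let $L$ be large. A \emph{presentation} of $v$ is a pair $(W,u)$, with $W\in\CW_M$ and $u$ an instance, such that $W(u)=v$. Let $\Omega_L$ be the set of all presentations of words of length at most $L$. We call $(W,u)\in\Omega_L$ \emph{generic} if the following hold.
\begin{itemize}
\item[(G1)] Every $u_j$ has length at least $\sqrt L$.
\item[(G2)] No word of length $\lfloor L^{1/4}\rfloor$ occurs twice in the list $u_1^{\pm1},\dots,u_p^{\pm1}$, and every subword of $u_j$ of that length involves all the letters of $A_j$.
\item[(G3)] The subwords of length $D$ which start at one of the first $M+1$ positions of one of the $u_j^{\pm1}$ are pairwise distinct, and each of them involves all the letters of the corresponding $A_j$.
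\end{itemize}
In a random tuple of reduced words, two given windows of length $l$ agree with probability $O((2r-1)^{-l})$. A given window misses a letter with probability $O((\frac{2r-3}{2r-1})^l)$. Also, the proportion of tuples violating (G1) tends to $0$. So we have
\begin{equation}\label{eq nongeneric}
|\{\text{non-generic elements of }\Omega_L\}|\le(\epsilon_D+o(1))\cdot L^b\lambda^L,
\end{equation}
where $\epsilon_D\to 0$ as $D\to\infty$ with $M$ fixed.

Set $E=M+D$. To \emph{shift} a presentation means to move both endpoints of every $u_j$ along $W(u)$ by at most $E$ letters, by the same amounts in all $m$ occurrences, and then to permute and invert variables. The shift is \emph{allowed} if the result is again a presentation. This means that the new subwords are disjoint, that the $m$ occurrences of each of them spell the same word in $A_j$, and that the new template belongs to $\CW_M$.

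\begin{lemma}\label{lem shift}
If $L$ is large, any two generic presentations of the same word differ by an allowed shift. Distinct allowed shifts of a generic presentation give distinct presentations.
\end{lemma}
\begin{proof}
Let $(W,u)$ and $(W',u')$ be generic presentations of $v$, and read both along a circle labeled by $v$. Consider an occurrence of $u_k'$. By (G1) it overlaps an occurrence of some $u_j^{\pm1}$ in a subword of length comparable to at least $\sqrt L$. In any other occurrence of $u_k'$, the copy of that subword has $\lfloor L^{1/4}\rfloor$ consecutive letters inside a single occurrence of some $u_i^{\pm1}$. By (G2) this is again $u_j$, with the same relative orientation and offset. So the $m$ occurrences of $u_k'$ are aligned, all in the same way, with the $m$ occurrences of $u_j$. From (G2) we also get $A_k'=A_j$.

Suppose that $u_k'$ extends by more than $E$ letters beyond one end of $u_j$. Choose $y\in\{y_j,y_j^{-1}\}$ so that this is the terminal end. Each occurrence of $y$ in $W$ and $W^{-1}$ is followed by a word $z$ of at most $M$ constants and then by a variable $y'$. The next $E$ letters of $v$ belong to $u_k'$, so they are spelled in $A_j$ and are the same for all $m$ occurrences. The last $D$ of them form the subword which starts at position $M-|z|+1$ of the word substituted for $y'$. By (G3), the variable $y'$ and the length $|z|$ are the same for all occurrences, and $y'$ has alphabet $A_j$. Then $z$ is also the same, and it is spelled in $A_j$. This contradicts (T2).

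For the same reason $u_j$ extends by at most $E$ letters beyond either end of $u_k'$. The assignment $k\mapsto j$ is then injective, hence bijective, and the first claim follows. The second holds because, by (G2), a shifted word determines which $u_j^{\pm1}$ it comes from and by how much the endpoints were moved.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
For $(W,u)\in\Omega_L$ let $\nu(W,u)\ge 1$ be the number of its allowed shifts, with the convention that $\nu=1$ if some $u_j$ has at most $2E$ letters. Outside of that case, $\nu$ depends only on $W$ and on the first and last $E$ letters of the $u_j$. By (I2), the sum
$$\Sigma(L)=\sum_{(W,u)\in\Omega_L}\frac 1{\nu(W,u)}$$
is such that $\Sigma(L)/(L^b\lambda^L)$ converges along each residue class modulo $m$.

If all presentations of a word are generic, then by Lemma \ref{lem shift} each of them has $\nu$ equal to their total number, and the word contributes exactly $1$ to $\Sigma(L)$. For any other word, the generic presentations contribute at most $1$ in total and each non-generic one contributes at most $1$. So \eqref{eq nongeneric} yields
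\begin{equation}\label{eq weights}
|N^M(L)-\Sigma(L)|\le(\epsilon_D+o(1))\cdot L^b\lambda^L.
\end{equation}
Letting $D\to\infty$, we get that $N^M(L)/(L^b\lambda^L)$ converges along each residue class. Letting $M\to\infty$ in \eqref{eq tail}, we get the same for $N_w(L)/(L^b\lambda^L)$.

To see that the limits are positive, fix $M$ and take $D$ large. By (I2) and \eqref{eq nongeneric} the number of generic presentations is then at least a positive multiple of $L^b\lambda^L$. By Lemma \ref{lem shift} each word has a bounded number of them. \qed

\subsection{Proof of Theorem \ref{currents}}
Fix $\epsilon>0$ and take first $M$ and then $D$ large. The estimates above show that, for large $L$, the uniform distribution on the words of type $w$ and length at most $L$ is $\epsilon$-close in total variation to the law of $W(u)$, where $(W,u)\in\Omega_L$ is chosen with probability proportional to $1/\nu$.

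Condition on $W$ and on the first and last $E$ letters of the $u_j$. The instance $u$ is then uniformly distributed, and by the count leading to (I2) the vector $(m|u_j|/L)_j$ becomes uniformly distributed on the simplex $\{t_j\ge0,\ \sum t_j=1\}$. By the law of large numbers, the frequencies of subwords in $u_j$ converge to those of $\mu_{A_j}$. So $\frac 1LW(u)$ converges in law to $\sum t_j\mu_{A_j}$. By part (2) of Proposition \ref{main proposition}, this is $\mu_A$ for some $A$ if $2r>n$, and $t\mu_A+(1-t)\mu_{X\setminus A}$ with $t$ uniform if $2r=n$.

Every accumulation point of the measures in the theorem is thus a convex combination of these finitely many laws. The coefficients are equal because the permutations of $X$ preserve both $\CO$ and word length. \qed

\section{The key observation}\label{sec taut}

In this section $w$ is any non-trivial conjugacy class. Let $(G,c)$ be a model. Its \emph{Whitehead graph} at a vertex $q$ has as vertices the oriented edges starting at $q$, and has an edge joining $d$ to $d'$ for every subpath $\bar dd'$ of $c$. The model is \emph{taut} if all its Whitehead graphs are connected and without cut vertices. Adding or erasing vertices of valence two does not affect this.

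\begin{prop}\label{prop taut}
Up to isomorphism, there are at most $(2M)^{18|w|}$ taut models $(G,c)$ in which $c$ has length $M$.
\end{prop}

A taut word $v\in\CO$ gives a taut model $(R,v)$, which determines $v$ up to permuting and inverting letters. So Theorem \ref{taut words} follows from the proposition.

\subsection{Unfolding}

\begin{lemma}\label{lem unfold}
For every $v\in\CO$ there are a taut model $(G,c)$ and a good labeling of $G$ under which $c$ reads $v$.
\end{lemma}
\begin{proof}
Start with the subrose covered by $v$. If the Whitehead graph at $q$ is disconnected, split $q$ into two vertices accordingly. This undoes a pinch. Suppose instead that it is connected and that $d$ is a cut vertex, separating the other oriented edges at $q$ into non-empty sets $D_1$ and $D_2$. Split $q$ into vertices $q_1$ and $q_2$ carrying $D_1$ and $D_2$. Replace $d$ by two edges which start at $q_1$ and $q_2$ and both end where $d$ ended. This undoes a fold.

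In both cases $c$ lifts to a loop crossing every edge, and the new graph maps to the old one by a good morphism. The number of vertices increases and never exceeds $|v|$, so the process stops.
\end{proof}

\begin{lemma}\label{lem rigid}
Let $(G,c)$ be a taut model and $g:G'\to G$ a good morphism. If $c$ lifts to a loop crossing every edge of $G'$, then $g$ is an isomorphism.
\end{lemma}
\begin{proof}
Since $g$ is onto, Lemma \ref{lem pinch} shows that it is a composition of folds and pinches. The loop is reduced and crosses every edge of each intermediate graph, so none of these has a vertex of valence one. If $g$ is not an isomorphism, consider the last move and the two vertices it identifies. The Whitehead graph at their common image is disconnected if the move is a pinch. If the move is a fold, it is disconnected by removing the folded edge. Both conclusions contradict tautness.
\end{proof}

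\subsection{Pairings}
A \emph{pairing} on $\{1,\dots,N\}$ is the restriction of a translation to an interval, with values in $\{1,\dots,N\}$. The next lemma is what frees us from having to bound the length of an automorphism.

\begin{lemma}\label{lem restriction}
If an equivalence relation on $\{1,\dots,N\}$ is generated by $k$ pairings, then its restriction to $\{1,\dots,N'\}$ is generated by at most $k$ pairings, for every $N'\le N$.
\end{lemma}
\begin{proof}
It suffices to treat $N'=N-1$. Inverting some pairings and discarding the trivial ones, assume that all of them translate to the right. Then $N$ lies in no domain. Let $g_1,\dots,g_j$ be those whose range contains $N$, with $g_1$ having the longest range. For $i\ge 2$ the range of $g_i$ is contained in that of $g_1$, and replacing $g_i$ by $g_1^{-1}g_i$ does not change the relation. Neither the domain nor the range of $g_1^{-1}g_i$ contains $N$. Now $N$ is paired only with $g_1^{-1}(N)$, and deleting this pair from $g_1$ does not affect the relation on $\{1,\dots,N-1\}$.
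\end{proof}

\begin{proof}[Proof of Proposition \ref{prop taut}]
Let $(G,c)$ be a taut model with $c$ of length $M$. Attach circles to $G$ to get a graph $G^+$ of rank $n$. There is a homotopy equivalence $R\to G^+$ which sends the petals to reduced paths and $w$ to a loop homotopic to $c$. Subdivide $R$ so that it becomes a morphism $R'\to G^+$.

The image of $w$ is a cyclic concatenation of $|w|$ reduced paths, which we call pieces. Tighten it by repeatedly choosing a junction at which there is backtracking and cancelling the longest possible segments of the two adjacent pieces. Each step either exhausts a piece or removes the backtracking at that junction. The number of pieces plus the number of backtracking junctions therefore decreases, and there are at most $2|w|$ steps. What survives is $c$, written as a concatenation of at most $|w|$ segments of petals of $R'$.

Each time two edges cancel, identify the corresponding edges of $R'$. This is a fold, unless they have been identified already. We end up with a homotopy equivalence $G'\to G^+$ and a lift $c'$ of $c$ to $G'$. Let $G''$ be the subgraph crossed by $c'$. Its fundamental group is a free factor of $\pi_1(G^+)$ contained in $\pi_1(G)$, so $G''\to G$ is good. By Lemma \ref{lem rigid} it is an isomorphism. In other words, two steps of $c$ cross the same edge of $G$ if and only if the cancellations force them to.

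Now list the $M$ steps of $c$, starting at the beginning of a surviving segment, and then the $M$ steps of the reversed loop. Continue the list with the oriented edges of each petal of $R'$ and of each reversed petal, in their order along the petal. Each cancellation step identifies two segments, and each surviving segment is identified with a segment of $c$. Counting both orientations, these identifications are at most $6|w|$ pairings on our list. On the first $2M$ entries, the relation they generate is that of being the same oriented edge of $G$.

By Lemma \ref{lem restriction}, this last relation is generated by at most $6|w|$ pairings on $\{1,\dots,2M\}$. There are at most $(2M)^3$ pairings on that set, so there are at most $(2M)^{18|w|}$ possible relations. Finally, the relation determines $(G,c)$. Indeed, since the Whitehead graphs are connected, two oriented edges start at the same vertex exactly when they are linked by a chain of turns of $c$.
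\end{proof}

\section{Proof of Proposition \ref{main proposition}}\label{sec proof}

Given $v\in\CO$, take a taut model $(G,c)$ and a good labeling as in Lemma \ref{lem unfold}. Since $w$ is not a power of a primitive element, $G$ is not a circle. We will fold $G$ in a particular order, read off a template for $v$, and then count the templates which arise in this way.

\subsection{Folding in a bounded number of steps}
We apply folds and pinches to $G$, always keeping the labeling good. Let $K$ denote the current graph. We still write $c$ for the image of the loop. It reads $v$, so it is reduced and $(K,c)$ is a model.

An edge of $K$ is \emph{old} if it is the image of at least two edges of $G$, and \emph{fresh} otherwise. By part (1) of Lemma \ref{lem edge} and because $\lambda^m=2r-1<2n-1$, we have:
\begin{equation}\label{eq old}
\text{Every old edge has multiplicity larger than }m.
\end{equation}
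Let $H$ be the union of the old edges. An \emph{arc} is a maximal path of fresh edges whose interior vertices have valence two in $K$. All edges of an arc $a$ have the same multiplicity $m_a$, and the label of $a$ is a reduced word.

Only two oriented edges of $G$ map to those at an interior vertex of an arc. Since there are no vertices of valence one, such a vertex has a single preimage, of valence two, at every earlier stage. So arcs lift to $G$, and distinct arcs never merge.

At each stage we perform the first of the following moves which is available.
\begin{itemize}
\item \emph{Tidy.} If the labeling is not an immersion on $H$, fold old edges until it is.
\item \emph{Slide.} Suppose that an end of an arc begins with the same letter as an old edge at the same vertex. Take the longest initial segment of the arc whose label can be read along a path in $H$ from that vertex, and fold it onto that path.
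\item \emph{Zip.} Suppose that two ends of arcs sit at the same vertex and begin with the same letter. Fold together their longest initial segments having the same label. If they are the two ends of one arc, these segments are disjoint and leave part of the arc fresh, because its label is reduced.
\item \emph{Pinch.} If the labeling is an immersion but not an embedding, apply Lemma \ref{lem pinch}.
\end{itemize}
The process stops when $K$ is a subrose of $R$.

\begin{lemma}\label{lem bounded}
The number of slides, zips and pinches is bounded in terms of $n$.
\end{lemma}
\begin{proof}
Initially there are at most $3n-3$ arcs. A pinch raises the rank, so there are at most $n$ pinches. Each of them creates at most two new arcs, and no other move creates any. There are thus at most $5n$ moves which use up a whole arc.

Consider a run of moves containing no pinch and no move using up an arc. After the first tidying, a slide does not change $H$. A zip attaches a hanging segment at a vertex where no old edge begins with the same letter, since otherwise we would have slid. So the labeling remains an immersion on $H$, and $H$ only grows by hanging trees. Two ends which have been zipped sit at the tip of the new segment and begin with different letters. For the rest of the run they can only move away from that tip along different branches, so they are not zipped again. This bounds the number of zips in the run. Between two zips each end slides at most once.
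\end{proof}

\subsection{Critical slides}
Suppose that an end of the arc $a$ slides in the component $H_0$ of $H$. We call the slide \emph{critical} if $m_a=m$, if $H_0$ has rank $r$, and if the core of $H_0$ has a single vertex. The labeling then identifies this core with a rose $R_A$. We call $A$ the \emph{alphabet} of the slide, and the segment of $a$ which gets folded its \emph{stretch}. By a \emph{lollipop} we mean a circle together with a segment attached to it, the \emph{stem}.

\begin{lemma}\label{lem critical}
Just before a critical slide of the arc $a$, the graph $K$ has rank $n$, the splitting dual to $a$ is optimal, and one of the following holds.
\begin{itemize}
\item[(E)] The arc is an ear: $r=n-1$ and $K=R_A\cup a$, with both ends of $a$ at the vertex of $R_A$.
\item[(B)] The arc is a bridge: it separates $K$, and $R_A$ is the component of the complement at the sliding end.
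\end{itemize}
In particular, the stretch is the longest initial segment of $a$ spelled in $A$. Moreover:
\begin{enumerate}
\item Every later stretch is contained in $a$, unless $K$ is the wedge of $R_A$ and a lollipop with stem $a$, and that stretch lies in the circle of the lollipop.
\item No later critical slide is made by the same end of $a$.
\end{enumerate}
\end{lemma}
\begin{proof}
Equality holds in part (2) of Lemma \ref{lem edge}. So $K$ has rank $n$, the dual splitting is optimal, and the component $K_0$ of the complement of $a$ containing $H_0$ consists of $R_A$ and some trees. The leaves of these trees are endpoints of $a$.

If $a$ separates, then $K_0$ is the union of $R_A$ and a segment leading to $a$. The edges of this segment have multiplicity $m$, so they are fresh by \eqref{eq old}. As there is an old edge at the sliding end, the segment is trivial and we are in case (B).

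If $a$ does not separate, then $K$ is the wedge of $R_A$ with a circle or a lollipop. All edges of the circle have multiplicity $m$, so they are fresh and the circle is $a$. In a lollipop, $c$ takes both turns between the stem and the circle. Since $v$ is reduced, neither end of $a$ could then slide. So we are in case (E).

There are no further pinches, because $K$ has rank $n$. Consequently the splitting dual to an edge does not change as long as the edge is fresh. To prove (1), let $d\not\subset a$ be an edge of $K$ which belongs to a later stretch. It is fresh, so we are in case (B). Also $m_d=m$, and each component of $K\setminus d$ has rank at most $r$.

If $d$ were separating, the component containing $R_A$ would be the union of $R_A$ and a segment running through $a$ to $d$. The edges of this segment have multiplicity $m$ and are fresh, so $d$ would belong to $a$. Hence $d$ does not separate. Then $r=n-1$, and $K$ is the wedge of $R_A$ and a lollipop whose circle contains $d$. By \eqref{eq old} again, the whole stem is $a$.

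For (2), suppose that the slide does not use up $a$. Afterwards the end begins with an edge $d$ whose label is not in $A^{\pm1}$. At a later critical slide of this end, the component of the complement at that end would be a rose of rank $r$ containing the image of $R_A$. It would thus have alphabet $A$. But $d$ would either still be the first edge of the arc, or have become an edge of that rose, and both are impossible.
\end{proof}

\subsection{The template}
Lift the stretches to $G$ and replace each of them by a single edge, labeled by a new variable whose alphabet is that of the slide. Call the resulting graph and loop $(G^\circ,c^\circ)$, and let $W$ be the word read by $c^\circ$. Each variable occurs $m$ times, and $v=W(u)$, where $u$ is the tuple of labels of the stretches.

\begin{lemma}\label{lem is template}
The word $W$ is a template, and it satisfies part (2) of Proposition \ref{main proposition}.
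\end{lemma}
\begin{proof}
We start with (T1). Given another instance $u'$, replace the stretches in $G$ by paths labeled by the $u_j'$. A critical slide is a homotopy equivalence which maps the stretch into $R_A$ and otherwise only identifies its two endpoints. The resulting graph does not depend on which word in $A$ the stretch spells. The other moves do not involve the edges of stretches which are yet to slide. We can therefore perform the same sequence of identifications on the new graph. Its labeling is then a composition of homotopy equivalences, pinches and an embedding. So it is good, and $W(u')\in\CO$.

Suppose that (T2) fails for $y$, $z$ and $y'$, and let $s$ and $s'$ be the oriented stretches corresponding to $y$ and $y'$. Then (T2) also fails for $(y')^{-1}$, $z^{-1}$ and $y^{-1}$, so we may assume that $s$ slides no later than $s'$. Let $K$, $a$ and $A$ be as in Lemma \ref{lem critical} for the slide of $s$. Every traversal of $s$, by $c$ or by the reversed loop, is followed by a path labeled $z$ and then by $s'$. These paths have the same endpoints and the labeling is good, so they are one and the same path $\zeta$.

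Suppose that $s$ points towards $R_A$. Then $\zeta s'$ begins with a path $z_1$ in $R_A$, followed by an end of $a$. If this is the end through which we arrived, then reading $c$ backwards gives $z_1=z_1^{-1}$, and $c$ is not reduced. Otherwise we are in case (E) and $c$ is a power of a loop crossing $a$ once. Then $w$ is a power of a primitive element, which we have excluded.

Suppose now that $s$ points away from $R_A$. The letter following $s$ belongs to $A^{\pm1}$, so $s$ is all of $a$. In case (E) this contradicts the injectivity of the labeling on $\pi_1$, so we are in case (B). After crossing a bridge one can only cross it again in the opposite direction, and we know that $y'\neq y^{-1}$. So $s'$ is a later stretch, and by Lemma \ref{lem critical} the arc $a$ is the stem of a lollipop. But $c$ and the reversed loop together enter the circle of the lollipop in both directions, whereas they should always continue along $\zeta s'$. This proves (T2).

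To count the variables, apply Lemma \ref{lem critical} to the first critical slide. In case (E) there are at most two stretches, both with alphabet $A$. A non-separating splitting is optimal, so $b\ge 1$.

In case (B), the other end of $a$ can slide critically only if the other side of $a$ has rank $r$, that is, if $2r=n$. Then $b=1$, and the two alphabets are complementary because together they generate $H_1(F)$. The only other stretches are those in the circle of a lollipop with stem $a$. There are at most two of these, and they have alphabet $A$. If there is one, then $r=n-1$ and the splittings dual to the stem and to the circle are both optimal, so $b=2$. In every case there are at most $b+1$ variables.
\end{proof}

Let $\CW$ be the set of templates obtained in this way from the elements of $\CO$. Parts (1) and (2) of Proposition \ref{main proposition} hold, and it remains to prove (3).

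\subsection{Counting templates}
We need a bound for the number of ways in which a slide can go.

\begin{lemma}\label{lem paths}
Let $H_0$ be a connected graph of rank $\rho\le n$ with at most $M$ edges. The number of reduced paths of length $l\le M$ starting at a given vertex is at most $C(M+1)^2\theta^l$, where $\theta=\max\{1,2\rho-1\}$ and $C$ depends only on $n$. If $\rho\ge 2$ and the core has more than one vertex, we can take $\theta=\sqrt{(2\rho-1)^2-1}$.
\end{lemma}
\begin{proof}
Such a path is determined by its endpoint and by its intersection with the core. The latter is empty or is a reduced path of length at most $l$ with a given initial vertex. Valences in the core are at most $2\rho$, and this gives the first claim.

Suppose that the core has more than one vertex. If some vertex has valence $2\rho$ then all others have valence two, and at least two oriented edges at the first vertex lead to them. Whether or not there is such a vertex, a non-trivial reduced path in the core has fewer than $(2\rho-1)^2$ reduced extensions by two edges. This gives the second claim.
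\end{proof}

Choose $1<\lambda_1<\lambda$ so close to $\lambda$ that $\sqrt{(2r-1)^2-1}\le\lambda_1^m$, and that
$$2\rho-1<\lambda^k\quad\Longrightarrow\quad 2\rho-1\le\lambda_1^k$$
for all integers $1\le\rho\le n$ and $k\ge 1$. Only finitely many of these conditions matter, so this is possible.

Let $W\in\CW$ have $|W|=M$. The loop $c^\circ$ has length at most $M+3m$, and $(G^\circ,c^\circ)$ is a taut model because it differs from $(G,c)$ by vertices of valence two. By Proposition \ref{prop taut} there are polynomially many possibilities for it.

Starting from this unlabeled model, we replay the folding process, with each critical slide collapsing the edge which stands for its stretch. All graphs involved have at most $M+3$ edges. We keep track of the labels of the old edges only. Tidying then requires no information. For each of the other moves we record the following.
\begin{itemize}
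\item For a pinch, the two vertices.
\item For a critical slide, the end which slides. The alphabet is determined by the labels on $H$.
\item For a zip, the two ends, the length $l$ of the zipped segments, and their label.
\item For any other slide, the end which slides, the length $l$, and the path followed in $H$.
\end{itemize}
Finally we record the labels of the at most $n$ edges which are still fresh at the end. This record determines the labels of all edges of $G^\circ$, and hence $W$.

By Lemma \ref{lem bounded} the record has a bounded number of entries. Apart from the labels of the zips and the paths of the non-critical slides, each entry can be chosen in polynomially many ways. Define the \emph{mass} of a zip or a non-critical slide to be the sum of the multiplicities of the fresh edges it folds.

A zip of length $l$ between arcs $a$ and $a'$ has mass $(m_a+m_{a'})l$. By part (1) of Lemma \ref{lem edge} and the choice of $\lambda_1$, the number of possible labels is at most
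$$2(2n-1)^l\le 2\lambda_1^{(m_a+m_{a'})l}.$$

A non-critical slide of length $l$ of the arc $a$, in a component $H_0$ of rank $\rho$, has mass $m_al$. By part (2) of Lemma \ref{lem edge}, either $2\rho-1<\lambda^{m_a}$, or $(\rho,m_a)=(r,m)$ and the core of $H_0$ has more than one vertex. In both cases Lemma \ref{lem paths} bounds the number of possible paths by
$$C(M+1)^2\lambda_1^{m_al}.$$

Each edge of $G$ is folded at most once while it is fresh, and the edges outside of the stretches have total multiplicity $M$. The masses of all these moves thus add up to at most $M$. It follows that the number of records, and hence the number of $W\in\CW$ with $|W|=M$, is at most a polynomial in $M$ times $\lambda_1^M$. Part (3) of Proposition \ref{main proposition} holds with any $\lambda_0\in(\lambda_1,\lambda)$. \qed

\end{document}
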